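# Topology of real cubics and other real hypersurfaces in large dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed degree $d\ge 3$ we find the logarithmic asymptotics of the number of topological types of non-singular real projective hypersurfaces of dimension $n\to\infty$. This number is $(d-1)^{(1+o(1))\,n^{d+1}/d!}$, and the torsion in a single homology group already distinguishes that many types. We also prove that real cubics are universal up to suspension: for every finite complex $L$ and all large $n$, some cubic has real locus $\mathbb{RP}^n\#\partial\mathcal N$, where $\mathcal N$ is a regular neighborhood of $\Sigma L$ in $\mathbb R^{n+1}$.

> *More is different.*
> P. W. Anderson, Science 177 (1972), p. 393

## 1. Introduction

### 1.1. The subject

Real quadrics are classified by their signature, so cubics are the first real hypersurfaces whose topology poses a problem. In small dimensions the answer is short. There are 2 deformation classes of cubic curves, 5 of cubic surfaces (Schläfli, Klein) and 9 of cubic threefolds (Krasnov [Kr]). Up to mirror symmetry, there are 75 classes of cubic fourfolds (Finashin and Kharlamov [FK1]).

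Finashin and Kharlamov completed the topological classification in these dimensions in [FK2]. Apart from one Seifert 3-manifold, every connected real cubic of dimension $n\le4$ is a *projective space with handles*, that is, a connected sum of $\mathbb{RP}^n$ with products of two spheres. They also constructed many cubics of this shape in higher dimensions. Beyond dimension four no classification is known (cf. [BW, §9]), and it has not been clear what kind of answer to expect.

When a list is out of reach, one can ask for its length. Orevkov and Kharlamov [OK] studied this counting form of Hilbert's sixteenth problem for fixed dimension and growing degree. They bounded the number of deformation classes from above through the degree of the discriminant. Their lower and upper bounds for its logarithm differ by a factor of order $\log d$. Upper bounds for the number of homotopy types in general semi-algebraic families are due to Basu and Vorobjov [BVo]. For fixed degree and growing dimension, we know of no lower bound in the literature for the number of topological types that comes near the discriminant bound.

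### 1.2. The main results

Let $\mathcal D(n,d)$ be the number of deformation classes of non-singular real hypersurfaces $X\subset P^{n+1}$ of degree $d$. Let $\mathcal H(n,d)$ be the number of isomorphism classes of the graded groups $H_*(X(\mathbb R);\mathbb Z)$. The numbers of homotopy types, homeomorphism types, diffeomorphism types and isotopy types of the real loci all lie between $\mathcal H(n,d)$ and $\mathcal D(n,d)$.

**1.2.1. Theorem.** *Fix $d\ge3$. As $n\to\infty$, both $\log\mathcal H(n,d)$ and $\log\mathcal D(n,d)$ are equal to*
$$
\frac{\log(d-1)}{d!}\;n^{d+1}\left(1+O\Big(\sqrt{\tfrac{\log n}{n}}\Big)\right).
$$
*In particular, real cubic $n$-folds have $2^{(1/6+o(1))n^4}$ topological types.*

For cubic surfaces, Klein found that the topological and the deformation classifications coincide. Theorem 1.2.1 says that in large dimension they still have the same size on the logarithmic scale. By contrast, the Smith–Thom inequality leaves only $e^{O(n^2)}$ possibilities for the mod 2 Betti numbers. Projective spaces with handles therefore form a vanishing fraction of the topological types of cubics.

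The next theorem describes a large family of the other types.

**1.2.2. Theorem.** *Let $L$ be a non-empty finite simplicial complex. For every sufficiently large $n$ there is a non-singular real cubic $n$-fold whose real locus is diffeomorphic to $\mathbb{RP}^n\#\partial\mathcal N$, where $\mathcal N$ is a smooth regular neighborhood of the suspension $\Sigma L$ in $\mathbb R^{n+1}$.*

For such a cubic, $H_i(X(\mathbb R))=H_i(\mathbb{RP}^n)\oplus\widetilde H_{i-1}(L)$ whenever $0<i<n-\dim L-1$. Thus every finitely generated abelian group, and every finite stable homotopy type, appears in a real cubic. The suspension cannot be omitted (see 6.1).

The new behavior begins immediately after the range treated in [FK2].

**1.2.3. Theorem.** *For every $n\ge5$ there is a non-singular real cubic $n$-fold with connected real locus and with torsion in $H_2(X(\mathbb R))$. It is not homotopy equivalent to a projective space with handles. For $n=5$ one can take $X(\mathbb R)=\mathbb{RP}^5\#M_2$, where $M_2$ is Smale's simply connected spin 5-manifold with $H_2=\mathbb Z/2\oplus\mathbb Z/2$.*

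To prove Theorem 1.2.1 we start from a hypersurface whose real singular locus consists of $(d-1)^{n-o(n)}$ tori of dimension $o(n)$. Each torus carries an integer label. We perturb the hypersurface using a polynomial $g$, so that a torus contributes a cyclic group to the homology exactly when $g$ exceeds a threshold there. The order of this group is the label, up to a power of 2. The prime factors of the total torsion then allow us to recover $g$.

Two ingredients are borrowed. Small complexes with large torsion come from the work of Newman [Nw], which builds on a construction of Speyer; we add "switches" to these complexes. The passage from higher degree to cubics on a sphere adapts a device of Nesterov [Ne]. In addition, the combinatorial counterpart of Theorem 1.2.1 is the enumeration of polynomial threshold functions by Baldi and Vershynin [BV], which extends Zuev's theorem (see also [An]). We do not use their result, since Lemma 4.3.1 gives directly what we need.

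### 1.3. Structure of the paper

Section 2 describes the perturbation of a hypersurface along a non-isolated double locus as a surgery. Section 3 applies this to the union of a sphere and a hyperplane and proves Theorems 1.2.2 and 1.2.3. Section 4 contains the combinatorial and arithmetic lemmas, and Section 5 proves Theorem 1.2.1. Section 6 discusses the limits of universality and some open questions.

### 1.4. Conventions

Homology has integer coefficients unless stated otherwise, and corners are smoothed without mention. Implied constants depend only on $d$. Polynomials of degree at most $d$ on $\mathbb R^{n+1}$ are regarded as sections of $\mathcal O(d)$ over $\mathbb{RP}^{n+1}$.

A real hypersurface without real singular points can be made non-singular by a small change of coefficients, which moves its real locus by an isotopy. We therefore ignore imaginary singular points.

We use the following standard fact (see [Du]). If $R$ is a non-negative polynomial on a compact real algebraic manifold, then every small $\varepsilon>0$ is a regular value of $R$, and the inclusion $\{R=0\}\subset\{R\le\varepsilon\}$ is a homotopy equivalence.

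## 2. Perturbations along a double locus

### 2.1. Admissible perturbations

Let $f$ be a smooth section of a real line bundle over a closed manifold, and let $Z$ be a closed submanifold of dimension $m$, possibly disconnected. We call $Z$ the *double locus of $f$, of type $(\nu,\nu')$*, if:

- $f$ vanishes transversally outside $Z$;
- $Z$ has a tubular neighborhood $Z\times D^\nu\times D^{\nu'}$, called the *tube*, over which the bundle is trivialized so that
$$f(z,\xi,\eta)=|\eta|^2-|\xi|^2 .$$

Both discs have the same small radius $\rho$.

A section $h$ is *admissible* if $0$ is a regular value of $h|_Z$. We then put
$$Y=\{z\in Z\mid h(z)\le0\},\qquad X_h=\{f+\delta h=0\},\qquad 0<\delta\ll1 .$$
Fix a section $e$ equal to $1$ on the tube, and write $X_+$ for $X_e$.

**2.1.1. Lemma.** *For small $\delta>0$ the hypersurface $X_h$ is smooth, and its isotopy class depends only on $h|_Z$. If $f$ is a function, the same holds for the region $\{f+\delta h\le0\}$.*

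*Proof.* Let $h_t$, $t\in[0,1]$, be a smooth family of admissible sections. It suffices to show that $f+\delta h_t$ vanishes transversally for all $t$ and all small $\delta>0$.

Otherwise there are $\delta_i\to0$, $t_i\to t$ and singular zeros $p_i$ converging to a point $p$, which must lie in $Z$. Write $p_i=(z_i,\xi_i,\eta_i)$. Vanishing of the derivatives in $\xi$ and $\eta$ gives $\xi_i,\eta_i=O(\delta_i)$. Hence $h_{t_i}(p_i)=-f(p_i)/\delta_i\to0$. The derivative of $h_{t_i}$ along $Z$ also vanishes at $p_i$. So $p$ is a critical zero of $h_t|_Z$, a contradiction. $\square$

### 2.2. The surgery

Assume that $\nu,\nu'\ge1$. In the tube, $X_+$ is given by $|\xi|^2=|\eta|^2+\delta$. Its part with $|\eta|\le\rho/2$ is thus identified with $S^{\nu-1}\times Z\times D'$, where $D'$ is the $\eta$-disc of radius $\rho/2$.

Choose a small $a\in(0,1)$ such that $h|_Z$ has no critical values in $[0,a]$. For $\delta\ll a$ put
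$$\widehat Y=\{(z,\eta)\mid h(z)+|\eta|^2/\delta\le a\}\subset Z\times D' .$$
This is a small neighborhood of $Y\times0$, and it deformation retracts onto $Y\times 0$.

**2.2.1. Proposition.** *The manifold $X_h$ is obtained from $X_+$ by removing the interior of $S^{\nu-1}\times\widehat Y$ and gluing in $D^\nu\times\partial\widehat Y$.*

*Proof.* By Lemma 2.1.1, after shrinking the tube we may assume that $h$ depends there only on $z$. Put $h_t=(1-t)h+te$ and $\varphi_t=h_t(z)+|\eta|^2/\delta$. In the tube, the equation $f+\delta h_t=0$ reads $|\xi|^2=\delta\varphi_t$.

Choose a smooth positive non-decreasing function $\psi$ with $\psi(s)=s$ for $s\ge a/2$. Define $X'_t$ by
$$|\xi|^2=\delta\,\psi(\varphi_t)$$
in the tube, and by $f+\delta h_t=0$ outside it. Where $\varphi_t<a/2$, each of the two equations forces $|\xi|,|\eta|=O(\sqrt\delta)$. So the two definitions agree near the boundary of the tube.

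All the $X'_t$ are smooth: in the tube because $\xi\ne0$ on them, and outside because $\delta$ is small. They form an isotopy from $X'_0$ to $X'_1=X_+$, which carries along the subsets $S^{\nu-1}\times Z\times D'$.

The hypersurfaces $X'_0$ and $X_h$ differ only in the part of the tube where $\varphi_0\le a$. There $X'_0$ is $S^{\nu-1}\times\widehat Y$. The corresponding part of $X_h$ projects to the disc $|\xi|^2\le\delta a$, with fibers the levels $\varphi_0=|\xi|^2/\delta$. These levels are regular, and the gradient flow of $\varphi_0$ identifies them with $\partial\widehat Y$. So this part is $D^\nu\times\partial\widehat Y$, attached by the identity of $S^{\nu-1}\times\partial\widehat Y$. $\square$

### 2.3. The effect on homology

**2.3.1. Corollary.** *Suppose that the part of $Y$ in each component of $Z$ lies in the interior of an embedded $m$-disc. Suppose also that $Y$ has the homotopy type of a complex of dimension at most $r$, where $\nu+r+2<\nu'+m$. Then*
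$$H_{\nu+1}(X_h)\cong H_{\nu+1}(X_+)\oplus H_1(Y).$$

*Proof.* Let $W=(X_+\times[0,1])\cup(D^\nu\times\widehat Y)$ be the trace of the surgery. The manifold $\widehat Y$ lies in a disjoint union $\Delta\subset Z\times D'$ of $(m+\nu')$-discs, so it is orientable. By excision and duality,
$$H_i(W,X_h)=H_i(\widehat Y,\partial\widehat Y)=H^{m+\nu'-i}(Y).$$
This vanishes for $i\le\nu+2$. Hence $H_{\nu+1}(X_h)=H_{\nu+1}(W)$.

The space $W$ is contained in $W'=(X_+\times[0,1])\cup(D^\nu\times\Delta)$, and $H_*(W',X_+)$ is concentrated in degree $\nu$. The boundary maps $H_i(W,X_+)\to H_{i-1}(X_+)$ factor through $H_i(W',X_+)$, so they vanish for $i>\nu$. Since $H_i(W,X_+)=H_{i-\nu}(Y)$, we obtain an exact sequence
$$0\to H_{\nu+1}(X_+)\to H_{\nu+1}(W)\to H_1(Y)\to0 .$$
The map $H_{\nu+1}(W)\to H_{\nu+1}(W')=H_{\nu+1}(X_+)$ splits it. $\square$

## 3. Universality of cubics

### 3.1. Cubic regions on spheres

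A *region of degree $e$* in $S^r$ is a set $\{h\le0\}$, where $h$ is a polynomial of degree at most $e$ and $0$ is a regular value of $h|_{S^r}$.

**3.1.1. Lemma.** *Let $e\ge3$, and let $Y\subset S^r$ be a region of degree $2e$. For every $s\ge(r+1)(r+2)-1$, there is a region of degree $e$ in $S^s$ homotopy equivalent to $Y$.*

*Proof.* Write the points of $\mathbb R^{s+1}$ as $(v,M,\zeta)$, where $v\in\mathbb R^{r+1}$ and $M$ is a square matrix of size $r+1$. After rescaling the coordinates, we may replace $S^s$ by the ellipsoid
$$2|v|^2+|M|^2+|\zeta|^2=3 .$$
Consider on it the cubic function $f=2-2v^{T}Mv$, and put $t=|v|^2$.

We have $v^TMv\le t|M|\le1$, where the second step is the inequality of means for $t,t,|M|^2$. So $f\ge0$, and its zero set is
$$Z=\{|v|=1,\ M=vv^T,\ \zeta=0\}\cong S^r .$$

Put $M'=M-vv^T$. On the ellipsoid,
$$f=|M'|^2+|\zeta|^2-(t-1)^2 .$$
At a point of $Z$, the tangent space to the ellipsoid is given by $2\,dt=-\langle vv^T,dM'\rangle$. So the quadratic part of $f$ is at least $\frac34|dM'|^2+|d\zeta|^2$, and $(dM',d\zeta)$ trivializes the normal bundle of $Z$. By the Morse–Bott lemma, $Z$ is a double locus of type $(0,s-r)$.

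Write $Y=\{h\le0\}$. Replacing products $v_iv_j$ by $M_{ij}$, we get a polynomial $\tilde h$ of degree at most $e$ with $\tilde h|_Z=h$. By Lemma 2.1.1, the region $\{f+\delta\tilde h\le0\}$ is isotopic to $\{|\eta|^2+\delta h(z)\le0\}$, which deformation retracts onto $Y$. $\square$

**3.1.2. Corollary.** *For every finite complex $L$ and all sufficiently large $n$, some region of degree $3$ in $S^{n-1}$ is homotopy equivalent to $L$.*

*Proof.* Embed $L$ in a sphere, take a smooth regular neighborhood, and approximate its defining function by a polynomial. This gives a region of degree $3\cdot2^i$ for some $i\ge1$. Apply Lemma 3.1.1 $i$ times. $\square$

### 3.2. Perturbing a sphere and a hyperplane

The following construction is a special case of the ramified connected sums of [FK2, §4], in which the resulting manifold can be identified completely.

**3.2.1. Proposition.** *Let $n\ge5$, and let $Y\subset S^{n-1}$ be a non-empty region of degree $3$ whose complement is non-empty and connected. Then some non-singular real cubic $n$-fold has real locus $\mathbb{RP}^n\#\partial\mathcal N'$, where $\mathcal N'\subset\mathbb R^{n+1}$ is a compact smooth domain homotopy equivalent to $\Sigma Y$. Moreover, $\partial\mathcal N'$ is connected and $\pi_1(\partial\mathcal N')\to\pi_1(\mathcal N')$ is an isomorphism.*

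*Proof.* In coordinates $(u,w)\in\mathbb R^n\times\mathbb R$, put $s=|u|^2+w^2-1$ and $f=ws$. The sphere $Z=\{w=s=0\}=S^{n-1}$ is a double locus of type $(1,1)$, with $w=\eta+\xi$ and $s=\eta-\xi$. Write $Y=\{h\le0\}$ with $h=h(u)$ of degree at most 3. The required cubic is $X_h$.

The part of $X_+=\{ws=-\delta\}$ in the half-ball $\{w>0,\ s<0\}$ is open and closed in $X_+$. It contains the sheet $\xi>0$ of $S^0\times Z\times D'$ and not the sheet $\xi<0$. A disconnected real cubic is $\mathbb{RP}^n\sqcup S^n$ [FK2, §2.3]. So $X_+=\mathbb{RP}^n\sqcup S^n$, with one sheet in each component.

Since $Y\neq Z$, the set $\widehat Y$ lies in an $n$-disc $\Delta\subset Z\times D'$. The surgery of Proposition 2.2.1 takes place inside two copies of $\Delta$, one in each component of $X_+$. By the disc theorem, $X_h=\mathbb{RP}^n\#\partial\mathcal N'$, where
$$\mathcal N'=(\Delta\times[-2,-1])\cup(\widehat Y\times[-1,1])\cup(\Delta\times[1,2])\subset\mathbb R^{n+1}.$$
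Clearly $\mathcal N'\simeq\Sigma Y$.

The boundary $\partial\mathcal N'$ consists of two copies of $S^n\smallsetminus\operatorname{Int}\widehat Y$ joined by $\partial\widehat Y\times[-1,1]$. Here we may view $Z\times D'$ as the equatorial band of $S^n$. Then $S^n\smallsetminus\widehat Y$ is the union of two contractible halves with connected intersection $\{h>a\}$, so it is simply connected.

Each component of $\widehat Y$ has connected boundary, namely the double of a component of $\{h\le a\}$. By van Kampen's theorem, the fundamental groups of $\partial\mathcal N'$ and $\mathcal N'$ are both identified, compatibly, with that of the graph having two vertices and one edge for each component of $Y$. $\square$

### 3.3. Proof of Theorem 1.2.2

Take $Y\simeq L$ as in Corollary 3.1.2. For $n>\dim L+2$, its complement is non-empty and connected by Alexander duality. So Proposition 3.2.1 applies, and it remains to identify $\mathcal N'$ with $\mathcal N$.

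A *thickening* of a finite connected complex is a compact manifold with a simple homotopy equivalence from that complex, such that the inclusion of the boundary induces an isomorphism on $\pi_1$. By Wall [Wa, §5], thickenings of a $k$-dimensional complex in dimension at least $\max(2k+1,6)$ are classified up to diffeomorphism by their stable tangent bundles.

The group $\pi_1(\Sigma L)$ is free, so its Whitehead group vanishes [St]. Hence $\mathcal N$ and $\mathcal N'$ are both parallelizable thickenings of $\Sigma L$, and they are diffeomorphic for large $n$. $\square$

### 3.4. Proof of Theorem 1.2.3

Write $\mathbb R^n=\mathbb R^5\times\mathbb R^{n-5}$, where $\mathbb R^5$ is the space of traceless symmetric $3\times3$ matrices. The determinant of the first component is a cubic function on $S^{n-1}$. It attains its maximum $c$ exactly on the orbit of $\operatorname{diag}(2,-1,-1)/\sqrt6$, which is an $\mathbb{RP}^2$.

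Thus $Y=\{\det\ge c-\varepsilon\}$ is a region of degree 3 homotopy equivalent to $\mathbb{RP}^2$. Its complement is non-empty and connected, since $n\ge5$. Proposition 3.2.1 gives a cubic $\mathbb{RP}^n\#\partial\mathcal N'$ with $\mathcal N'\simeq\Sigma\mathbb{RP}^2$. By the Mayer–Vietoris sequence and Alexander duality,
$$H_2(X(\mathbb R))=H_2(\partial\mathcal N')=H_2(\mathcal N')\oplus H^{n-2}(\mathcal N').$$
This group is $\mathbb Z/2$ for $n>5$ and $\mathbb Z/2\oplus\mathbb Z/2$ for $n=5$. For a projective space with handles, $H_2$ is free.

For $n=5$, the manifold $\partial\mathcal N'$ is simply connected and stably parallelizable. Closed simply connected spin 5-manifolds are determined by $H_2$ [Sm], so $\partial\mathcal N'=M_2$. $\square$

## 4. Torsion, primes and polynomials

In this section $q\ge2$ is a fixed integer. Later it will be $d-1$.

### 4.1. Complexes with switches (cf. [Nw])

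**4.1.1. Lemma.** *There is a constant $C=C(q)$ with the following property. Given integers $1\le t\le b$ and $0<N_0<q^b$, there exist a two-dimensional simplicial complex $L$ and edges $e_{ij}$ of $L$, for $1\le i\le t$ and $0\le j<q$, such that:*

1. *$L$ has at most $C\sqrt b$ vertices, and each edge lies in at most $C$ triangles.*
2. *For $\mathbf j=(j_1,\dots,j_t)\in\{0,\dots,q-1\}^t$, let $L_{\mathbf j}$ be obtained from $L$ by deleting all edges $e_{ij}$ with $j\ne j_i$, together with the triangles containing them. Then $\operatorname{Tors}H_1(L_{\mathbf j})$ is cyclic of order*
$$N(\mathbf j)=N_0+\sum_{i=1}^t j_iq^{i-1}.$$

*Proof.* Write $N_0=\sum_{i=1}^b c_iq^{i-1}$ with $0\le c_i<q$. Take generators $\gamma_1,\dots,\gamma_b,\sigma_0,\dots,\sigma_b$ and the relations
$$\gamma_{i+1}=q\gamma_i\ \ (i<b),\qquad \sigma_0=0,\qquad\sigma_b=0,\qquad\sigma_i=\sigma_{i-1}+c_i\gamma_i\ \ (i>t).$$
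Add the optional relations
$$r_{ij}:\quad\sigma_i=\sigma_{i-1}+(c_i+j)\gamma_i\qquad(i\le t,\ 0\le j<q).$$
If only the $r_{ij_i}$ are kept among the optional relations, the abelian group presented is $\mathbb Z/N(\mathbf j)$.

Represent the generators by disjoint oriented circles with three vertices each. Each relation equates to zero a signed sum of $s\le2q$ generators. For each relation, attach a sphere with $s$ holes to the corresponding circles.

For each $s$ use a fixed triangulation of this surface, with three vertices on each boundary component, chosen so that:

- every non-boundary edge has an interior endpoint;
- no interior vertex is adjacent to two boundary components;
- some edge has both endpoints in the interior.

The result is a simplicial complex $\Lambda$ with $v=O(b)$ vertices, all of degree at most some $\kappa=\kappa(q)$. Let $e_{ij}$ be an edge with interior endpoints in the surface of $r_{ij}$.

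Up to homotopy, attaching a sphere with holes adds some arcs and one 2-cell, and this cell imposes the given relation in homology. Deleting $e_{ij}$ punctures the surface, so that only the arcs remain. Therefore $H_1(\Lambda_{\mathbf j})$ is the sum of $\mathbb Z/N(\mathbf j)$ and a free group.

To reduce the number of vertices we follow [Nw]. We color the vertices so that adjacent vertices get different colors and different edges get different pairs of colors. Proceed one vertex at a time, using each color at most $\lceil\sqrt v\rceil$ times. When coloring $x$, avoid:

- the exhausted colors;
- the colors of vertices at distance at most 2 from $x$;
- the colors already joined by an edge to the color of a neighbor of $x$.

This excludes at most $\sqrt v+\kappa+\kappa^2+\kappa^2\lceil\sqrt v\rceil$ colors. So $O(\sqrt b)$ colors suffice.

Let $L$ be obtained from $\Lambda$ by identifying vertices of the same color. The map $\Lambda\to L$ is bijective on edges and on triangles, which gives (1). It also identifies the boundary maps $\partial_2$ of $\Lambda_{\mathbf j}$ and $L_{\mathbf j}$. Since $\operatorname{Tors}H_1=\operatorname{Tors}\operatorname{coker}\partial_2$, we get (2). $\square$

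We now place such complexes in a torus. Let
$$T^m=\{u_\alpha^2+v_\alpha^2=1,\ \alpha=1,\dots,m\},\qquad y_\alpha=1+u_\alpha\in[0,2],\qquad y_\sigma=\prod_{\alpha\in\sigma}y_\alpha .$$
For a two-dimensional complex $L$ with vertices in $\{1,\dots,m\}$, define $O(L)\subset T^m$ by the equations
$$\sum_\alpha y_\alpha=1,\qquad y_\sigma=0\ \text{ for all }\sigma\notin L\text{ with }1\le|\sigma|\le3 .$$

**4.1.2. Lemma.** *If each edge of $L$ lies in at most $C$ triangles, then $O(L)$ is a polyhedron of dimension at most $C+1$. The groups $H_1(O(L))$ and $H_1(L)$ have the same odd torsion.*

*Proof.* Let $\bar L$ consist of the sets all of whose subsets of size at most 3 belong to $L$. Its 2-skeleton is $L$. An edge of an $s$-simplex lies in $s-1$ of its triangles, so $\dim\bar L\le C+1$.

The coordinates $\operatorname{sign}(v_\alpha)y_\alpha$ identify $O(L)$ with a subcomplex of the boundary of the cross-polytope in $\mathbb R^m$. This subcomplex is the union of the images of $\bar L$ under the group $\{\pm1\}^m$ of sign changes.

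Over $\mathbb Z[\frac12]$, its chain complex splits according to the characters of this group, which are indexed by subsets $S\subset\{1,\dots,m\}$. The summand of $S$ has one generator for each simplex of $\bar L$ containing $S$. For $S=\varnothing$, it is the chain complex of $\bar L$. For a non-empty face $S$, it is the augmented chain complex of the link of $S$, shifted by $|S|$. The first homology of the latter is $\widetilde H_{1-|S|}(\operatorname{lk}S;\mathbb Z[\frac12])$, which is free. $\square$

### 4.2. Large prime factors ([Te])

Let $\Psi(x,y)$ count the positive integers up to $x$ with no prime factor greater than $y$. By [Te, Theorem III.5.1],
$$\Psi(x,y)\le C_0\,x\exp\Big(-\frac{\log x}{2\log y}\Big)\qquad(x\ge y\ge2),$$
where $C_0$ is an absolute constant.

**4.2.1. Lemma.** *For all integers $Q\ge2$ and $\omega\ge1$, there is an integer $N_0\in[1,Q^\omega]$ such that all but at most $2C_0Qe^{-\omega/2}$ of the numbers $N_0,\dots,N_0+Q-1$ have a prime factor greater than $Q$.*

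*Proof.* The number of exceptions, summed over all $N_0\in[1,Q^\omega]$, is at most $Q\,\Psi(2Q^\omega,Q)$. Choose $N_0$ for which this number does not exceed the average. $\square$

Such a prime factor is odd and divides only one of these $Q$ consecutive numbers.

### 4.3. Zeros modulo a prime

Let $A$ be a set of $q$ integers with zero sum. Let $M=\sum_{i\le d}\binom ki$ be the number of multilinear monomials of degree at most $d$ in $k$ variables. For a prime $p$, let $\mathcal G$ be the set of the $p^M$ linear combinations of these monomials with coefficients in $\{0,\dots,p-1\}$. For $g\in\mathcal G$ put
$$V_g=\{x\in A^k\mid g(x)\equiv0 \bmod p\}.$$

**4.3.1. Lemma.** *Suppose that the elements of $A$ are distinct modulo $p$ and that $\mu=q^k/p\ge4M^2q^{2d}$. Let $\mathcal B\subset A^k$ have at most $p/4$ elements. Then at least half of the polynomials $g\in\mathcal G$ satisfy both of the following:*

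1. *$V_g\cap\mathcal B=\varnothing$;*
2. *no non-zero real multilinear polynomial of degree at most $d$ vanishes on $V_g$.*

*Proof.* Choose $g\in\mathcal G$ uniformly at random. Its constant and linear terms make the values $g(x)\bmod p$, $x\in A^k$, uniformly distributed and pairwise independent. In particular, (1) fails with probability at most $1/4$.

Put $\sigma^2=\frac1q\sum_{a\in A}a^2$. Let $\mathbf e(x)\in\mathbb R^M$ have coordinates $\prod_{i\in S}(x_i/\sigma)$, $|S|\le d$. These functions are orthonormal for the uniform probability measure on $A^k$, and $|\mathbf e(x)|^2\le Mq^d$. So the matrix
$$G=\sum_{x\in V_g}\mathbf e(x)\mathbf e(x)^T$$
has expectation $\mu I$. By pairwise independence, in the Hilbert–Schmidt norm,
$$\mathbb E\,\|G-\mu I\|^2\le\frac1p\sum_{x\in A^k}|\mathbf e(x)|^4\le\mu M^2q^{2d}\le\frac{\mu^2}4 .$$

If (2) fails, then $G$ is singular, and so $\|G-\mu I\|\ge\mu$. By Markov's inequality, this has probability at most $1/4$. $\square$

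## 5. Proof of the counting theorem

Throughout this section, $q=d-1$ and $n$ is large.

### 5.1. The upper bound (cf. [OK])

The discriminant $\operatorname{Disc}$ is a polynomial of degree $E=(n+2)q^{n+1}$ in $M_0=\binom{n+d+1}{d}$ coefficients [GKZ]. Its complement in $\mathbb R^{M_0}$ is homeomorphic to the hypersurface $\{z\cdot\operatorname{Disc}=1\}$ in $\mathbb R^{M_0+1}$. By Milnor's bound [Mi], this hypersurface has at most $(E+1)(2E+1)^{M_0}$ components. Hence
$$\log\mathcal H(n,d)\le\log\mathcal D(n,d)\le\frac{\log q}{d!}\,n^{d+1}\Big(1+O\Big(\frac{\log n}{n}\Big)\Big).$$
The rest of the section proves the lower bound for $\mathcal H(n,d)$.

### 5.2. Choice of parameters

**5.2.1. Lemma.** *There are distinct integers $a_0,\dots,a_{q-1}$ of size $n^{O(1)}$, with zero sum, such that the polynomial $P(x)=\int_0^x\prod_j(s-a_j)\,ds$ satisfies*
$$\sum_j r_jP(a_j)\ne0$$
*for every non-zero integer vector $r$ with $\sum r_j=0$ and $|r_j|\le n+1$.*

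For cubics one can simply take $a_0=-1$ and $a_1=1$.

*Proof.* For a given $r$, the sum is a homogeneous, translation invariant polynomial $\Phi_r$ in the $a_j$. It is non-zero: if $r_i\ne0$, then at the point where $a_i=1$ and all other $a_j=0$, its value is $r_i\int_0^1(s-1)s^{q-1}ds\ne0$.

The product of all the $\Phi_r$ and all the differences $a_i-a_j$, $i<j$, has degree $n^{O(1)}$. So it is non-zero at some integer point of size $n^{O(1)}$. Replace $a_j$ by $qa_j-\sum_i a_i$ to make the sum zero. $\square$

Put $A=\{a_0,\dots,a_{q-1}\}$. We choose the remaining parameters in the following order.

1. Put $J=(n+1)^d\max|a_j|^d$ and $\mu_0=8(n+1)^{2d}q^{2d}$. Let $\ell=O(\log n)$ be the least integer with $2^{\ell-1}>2J$.
2. Choose an integer $\omega=O(\log n)$ with $2C_0q^\ell e^{-\omega/2}\le1/(8\mu_0)$.
3. Put $m=\lceil C\sqrt{\omega n+1}\,\rceil$, with $C$ from Lemma 4.1.1, and $K=n+1-3m$. Write $K=K_0+\dots+K_{q-1}$, where each $K_j$ is $\lfloor K/q\rfloor$ or $\lceil K/q\rceil$.
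4. Put $k=K-\lceil C_1\sqrt{n\log n}\,\rceil$. Call $x\in A^k$ *unbalanced* if some $a_j$ occurs in $x$ more than $K_j-\ell$ times. By Hoeffding's inequality, we can fix the constant $C_1$ so that the proportion of unbalanced points is at most $1/(8\mu_0)$.
5. By Bertrand's postulate, choose a prime $p$ with $\mu_0/2\le q^k/p\le\mu_0$.

With these choices,
$$k=n-O(\sqrt{n\log n}),\qquad\log p=k\log q-O(\log n).\tag{5.1}$$

Put $t=k+\ell\le K$ and $Q=q^t$. Take $N_0$ from Lemma 4.2.1, and then $L$ from Lemma 4.1.1 with $b=\omega t+1$. The complex $L$ has at most $m$ vertices, which we number by elements of $\{1,\dots,m\}$.

To a point $(x,x')=(a_{j_1},\dots,a_{j_t})\in A^k\times A^\ell$ we attach the complex $L_{x,x'}=L_{\mathbf j}$ and the *label* $N(x,x')=N(\mathbf j)$. Each of the numbers $N_0,\dots,N_0+Q-1$ occurs exactly once as a label.

Let $\mathcal B\subset A^k$ consist of the unbalanced points, together with the points $x$ for which some label $N(x,x')$ has no prime factor greater than $Q$. By choices 2, 4 and 5,
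$$|\mathcal B|\le \frac{q^k}{4\mu_0}\le\frac p4 .$$
Also $M\le(n+1)^d$, and $p$ exceeds all differences of elements of $A$. So Lemma 4.3.1 applies. Denote by $\mathcal G^*$ the set of polynomials satisfying its two conclusions, so that $|\mathcal G^*|\ge p^M/2$.

### 5.3. A hypersurface singular along many tori

Define a polynomial $B(u,v,w)$ of degree $d$ as follows, where $s=u^2+v^2+w^2-1$:
$$
B=\begin{cases}w\,s\,(s+2)^{(d-3)/2}&\text{if $d$ is odd},\\[2pt](s+w)(s-w)(s+2)^{(d-4)/2}&\text{if $d$ is even}.\end{cases}
$$
Its real zero set is the union of two smooth surfaces meeting transversally along the circle $\{w=0,\ u^2+v^2=1\}$. This circle is the critical set of $B$ at level zero. Near it, $B=\eta^2-\xi^2$ in suitable normal coordinates.

The leading form of $B$ is $w(u^2+v^2+w^2)^{(d-1)/2}$ or $(u^2+v^2+w^2)^{d/2}$. In either case it has no real critical point other than the origin.

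Consider the following polynomial in $K+3m=n+1$ variables:
$$f=\sum_{i=1}^KP(x_i)-\sum_{j=0}^{q-1}K_jP(a_j)+\sum_{\alpha=1}^m\kappa_\alpha B(u_\alpha,v_\alpha,w_\alpha).$$
The polynomial $B$ has finitely many critical values. So we can choose $0<\kappa_1\ll\dots\ll\kappa_m$ such that
$$\Big|\sum_\alpha\kappa_\alpha b_\alpha\Big|>2K\max_j|P(a_j)|$$
whenever the $b_\alpha$ are critical values of $B$, not all zero.

Let $\Omega\subset A^K$ be the set of points in which each $a_j$ occurs exactly $K_j$ times.

**5.3.1. Lemma.** *The section $f$ over $\mathbb{RP}^{n+1}$ has double locus $Z=\Omega\times T^m$, of a type $(\nu,\nu')$ with $\nu,\nu'\ge m$ and $\nu\le\nu'+q$.*

*Proof.* The leading form of $f$ has no non-zero real critical points, so there are no real singular points at infinity.

At a finite singular point, each $x_i$ lies in $A$ and each $(u_\alpha,v_\alpha,w_\alpha)$ is critical for $B$. By the choice of the $\kappa_\alpha$, the equation $f=0$ forces all the values of $B$ to vanish. By Lemma 5.2.1, it then forces $(x_1,\dots,x_K)\in\Omega$. Conversely, every point of $\Omega\times T^m$ is singular.

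The normal form follows from that of $B$ and from the Morse lemma for $P$. It shows that $\nu-m$ is the sum of the $K_j$ over the local maxima $a_j$ of $P$, and $\nu'-m$ is the sum over the local minima. Since $P$ has positive leading coefficient, it has at least as many minima as maxima. Hence $\nu\le\nu'+q$. $\square$

As in Section 2, let $X_+$ be the real locus of $f+\delta=0$. We shall not need to compute its homology.

### 5.4. The perturbations

Split the variables $x_1,\dots,x_K$ into three groups $(x,x',x'')$ of sizes $k$, $\ell$ and $K-t$.

Let $\lambda_j$ be the polynomial of degree at most $q-1=d-2$ that vanishes at $a_j$ and equals $1$ at the other points of $A$. In the notation of 4.1, put
$$R=\Big(\sum_\alpha y_\alpha-1\Big)^2+\sum_{\substack{\sigma\notin L\\1\le|\sigma|\le3}}y_\sigma+\sum_{i=1}^t\sum_{j=0}^{q-1}\lambda_j(x_i)\,y_{e_{ij}} .$$
This polynomial has degree at most $d$, and all its summands are non-negative on $Z$. Its zero set in the torus over $(x,x',x'')\in\Omega$ is $O(L_{x,x'})$.

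The variables $x'$ encode a threshold. Put $\beta_i=(x'_i-a_0)/(a_1-a_0)$ and $\theta=1/\sqrt2$, and define the affine function
$$\tau(x')=p\Big(\sum_{i=1}^{\ell-1}2^{i-1}\beta_i-J\Big)+\beta_\ell-\theta .$$
Its values on $A^\ell$ are irrational. They include $pc-\theta$ and $pc+1-\theta$ for every integer $c$ with $|c|\le J$.

For $g\in\mathcal G$ and small $\varepsilon>0$ put
$$h_g=R-\varepsilon\big(g(x)-\tau(x')\big).$$
Let $X_g$ be the real locus of $f+\delta h_g=0$, where $0<\delta\ll\varepsilon$.

**5.4.1. Proposition.** *The manifold $X_g$ is diffeomorphic to the real locus of a non-singular real hypersurface of degree $d$. Up to 2-primary torsion,*
$$\operatorname{Tors}H_{\nu+1}(X_g)\cong\operatorname{Tors}H_{\nu+1}(X_+)\oplus\bigoplus_{\substack{(x,x',x'')\in\Omega\\ g(x)>\tau(x')}}\mathbb Z/N(x,x').$$

*Proof.* On the torus over $(x,x',x'')$, the function $h_g$ is $R$ minus a small non-zero constant.

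If $g(x)<\tau(x')$, then $h_g>0$ on this torus. If $g(x)>\tau(x')$, then $0$ is a regular value there, and the region $\{h_g\le0\}$ is homotopy equivalent to $O(L_{x,x'})$. This region lies in the interior of the $m$-disc $\{y_\alpha\le3/2\text{ for all }\alpha\}$, because $\sum y_\alpha$ is close to $1$ on it.

So $h_g$ is admissible. Corollary 2.3.1 applies with $r=C+1$, since $\nu\le\nu'+q$ and $m\to\infty$. Lemmas 4.1.1 and 4.1.2 give the odd torsion of $H_1(Y)$. $\square$

### 5.5. Recovering the polynomial from the torsion

**5.5.1. Lemma.** *For $g\in\mathcal G^*$, the groups $\operatorname{Tors}H_{\nu+1}(X_g)$ have pairwise different orders.*

*Proof.* Let $x\in A^k\smallsetminus\mathcal B$ and $x'\in A^\ell$. Since $x$ is not unbalanced, $(x,x')$ extends to a point of $\Omega$. The label $N(x,x')$ has a prime factor $\pi>Q$, which is odd and divides no other label.

By Proposition 5.4.1, we have $g(x)>\tau(x')$ if and only if $\pi$ occurs to a higher power in $|\operatorname{Tors}H_{\nu+1}(X_g)|$ than in $|\operatorname{Tors}H_{\nu+1}(X_+)|$. So the order of the torsion determines the sign of $g(x)-\tau(x')$ for all $x\notin\mathcal B$ and all $x'$.

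Suppose that $g,g'\in\mathcal G^*$ give the same order, and let $x\in V_g$. Then $x\notin\mathcal B$, and $g(x)=pc$ for an integer $c$ with $|c|\le J$. Comparing with the two thresholds adjacent to $pc$, we get
$$pc-\theta<g'(x)<pc+1-\theta .$$
As $g'(x)$ is an integer, it equals $pc$. Thus $g-g'$ vanishes on $V_g$, and Lemma 4.3.1(2) gives $g=g'$. $\square$

It follows that $\mathcal H(n,d)\ge p^M/2$. By (5.1),
$$\log\mathcal H(n,d)\ge\binom kd\log p-\log2=\frac{\log q}{d!}\,n^{d+1}\Big(1-O\Big(\sqrt{\tfrac{\log n}{n}}\Big)\Big).$$
Together with 5.1, this proves Theorem 1.2.1. $\square$

## 6. Concluding remarks

### 6.1. Why a suspension is needed

By [FK2, §6.4], every deformation class of real cubics contains a small perturbation $F$ of a form $y(f_2(x)-y^2)$, where $f_2$ is a non-degenerate quadratic form. The complement of the real locus is homeomorphic to $U=\{F>0\}\subset S^{n+1}$.

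Before the perturbation, the positive set has two pieces. One is the star-shaped set $\{y<0,\ f_2<y^2\}$. The other, $\{y>0,\ f_2>y^2\}$, is empty or homotopy equivalent to a sphere. The perturbation joins them by a neck over a region of their common edge. Hence $U$ is contractible or has the homotopy type of the mapping cone of a map to a sphere. It therefore becomes a suspension after attaching at most one cell.

In particular, triple cup products of positive-degree classes vanish in $U$. The double cover of $X(\mathbb R)$ is the common boundary of $U$ and $-U$. For $n\ge2$, each of its degree one cohomology classes is a sum of classes restricted from the two sides. So any product of five classes in $H^1(X(\mathbb R);\mathbb Q)$ vanishes. Theorem 1.2.2 would thus be false with a 5-torus in place of $\Sigma L$.

### 6.2. The size of the torsion

Taking $h=R-\varepsilon$ in 5.4 makes all the tori contribute at once. This gives a single hypersurface of degree $d$ whose real locus has $\pi$-torsion for at least $(d-1)^{n-O(\sqrt{n\log n})}$ different primes $\pi$. The order of its torsion is doubly exponential in $n$, although the homology of its complex locus is torsion-free.

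### 6.3. Open questions

Theorem 1.2.2 and the restriction in 6.1 differ by one cell. We do not know whether a finite connected complex must be homotopy equivalent to a suspension if the conclusion of Theorem 1.2.2 holds with this complex in place of $\Sigma L$.

The complete list of real cubic fivefolds also remains unknown. By Theorem 1.2.3, finding it includes deciding which Smale manifolds occur as connected summands.
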